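\documentclass[aps,prl,onecolumn,amsmath,amssymb]{revtex4}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{How many levels of a quantum graph are universal?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that up to $B^{1-\eps}$ consecutive level spacings of an individual
chaotic quantum graph with $B$ bonds are jointly distributed like the complete
spectrum of a matrix from the circular orthogonal ensemble: the two can be
matched, spacing by spacing, with polynomially small mean error. The vertex
matrices are fixed, and are assumed to have small entries and a classical gap.
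The exponent is optimal, since no such matching exists beyond $4B\ln B$ levels.
\end{abstract}

\maketitle

According to the conjecture of Bohigas, Giannoni and Schmit~\cite{BGS}, the
levels of a single chaotic quantum system fluctuate like those of a random
matrix. Periodic--orbit sums support this view~\cite{orbits}, and it has recently
been proved for several sparse ensembles: random regular
graphs~\cite{BH,HHW}, Erd\H{o}s--R\'enyi graphs~\cite{ER} and weakly disordered
Anderson models~\cite{YY}. These theorems identify the joint law of a
\emph{bounded} number of neighboring levels. They leave open a question peculiar
to individual systems. Such a system is fixed by few parameters, so a long enough
stretch of its spectrum must reveal that it is not random. How long can the
stretch be?

Here we answer this question, up to a factor $B^{\eps}$, for a class of quantum
graphs~\cite{KS,review} with $B$ bonds. Tanner~\cite{Tanner} proposed that a gap
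of the classical propagator implies universality. Gnutzmann and
Altland~\cite{GA} derived the two--point function of the Gaussian orthogonal
ensemble (GOE) from a supersymmetric $\sigma$--model, and remarked that their
argument should extend to correlation functions of order below $B$. Pluha\v{r}
and Weidenm\"uller~\cite{PW} treated all fixed orders. These derivations use a
saddle--point approximation whose error is not rigorously controlled. Maltsev and
Osman~\cite{MO} obtained rigorous results on mesoscopic linear statistics for
random ensembles of graphs. We control the full joint law of $B^{1-\eps}$ levels
of one deterministic graph.

After the usual passage from the spectral average to a phase average~\cite{BG},
the proof has two ingredients. \textit{i.)} We cut all bonds open and close them
again in random order. The scattering matrix of the bonds still open is then a
martingale, and yields the correlations of eigenfunctions that are far apart in
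the spectrum. The analysis resembles that of randomized Gaussian
elimination~\cite{Kyng}; resolvents on sampled vertices appear in~\cite{ER}.
\textit{ii.)} A small random change of all phases moves the levels almost as in
Dyson's Brownian motion~\cite{Dyson}, and this motion contracts the difference of
two spectra. Fourth moments of eigenvectors were combined with stationarity
in~\cite{HHW}, and couplings of Dyson's motion were developed for Wigner matrices
in~\cite{coupling}. Our last step is an analog, for levels, of the bound of a
transport distance by a Stein discrepancy~\cite{LNP}. Unlike a Wigner matrix, our
system has hardly more parameters than there are levels to be matched.

We consider a time--reversal invariant graph without loops or multiple bonds.
Each vertex carries a fixed symmetric unitary scattering matrix. Let $\Sigma$ be
their direct sum, acting on the $2B$ bond ends, and let $\sigma_1$ exchange the
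two ends of each bond. We write $P_b$ for the projector on bond $b$ and
$L=\sum_bL_bP_b$ for the matrix of lengths. The levels are the positive zeros of
$\det(1-e^{ixL}\sigma_1\Sigma)$, with multiplicity. In units where
$\sum_bL_b=\pi$, their spacings $s_1,s_2,\dots$ have mean one. The spectral
average defines the law of $N$ consecutive spacings,
\[
 \lim_{J\to\infty}\frac1J\sum_{j=1}^{J}\delta_{(s_{j+1},\dots,s_{j+N})}.
\]
We compare it with the law of \emph{all} $N$ unfolded spacings $\tilde s_j$ of an
$N\times N$ matrix from the circular orthogonal ensemble (COE), read from a
uniformly chosen eigenvalue onward. The distance is
\[
 d_N=\inf\ \E\,\frac1N\sum_{j=1}^N|s_j-\tilde s_j| ,
\]
where the infimum is over all couplings of the two laws.

The classical propagator is $F_{ij}=|(\sigma_1\Sigma)_{ij}|^2$. Since it need not
be normal, we define its gap $\Delta_g$ as the minimum of $\|(1-F)v\|$ over unit
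vectors $v$ orthogonal to the equidistribution. Our hypotheses are:
(i) the lengths are rationally independent;
(ii) $\max L_b\le\Lambda\min L_b$;
(iii) $F_{ij}\le B^{-\kappa}$ for all $i,j$;
(iv) $\Delta_g\ge B^{-\delta}$.
For example, on a regular graph of degree at least $B^\kappa$ with Fourier
matrices at the vertices, (iii) holds and $\Delta_g\ge g/(1+g)$, where $g$ is the
gap of the simple random walk. Complete graphs with these vertices are included.

\medskip\noindent\textbf{Theorem.} \emph{Fix $\kappa,\eps\in(0,\frac12)$ and
$\Lambda>1$. There is $\delta>0$ such that, for all large $B$, every graph obeying
(i)--(iv) satisfies}
\begin{equation}\label{main}
 d_N\le B^{-\min(\kappa,\eps)/10^4}\qquad\text{for } B^\eps\le N\le B^{1-\eps}.
\end{equation}
\emph{Conversely, for all large $B$, (i) and (ii) alone imply}
\begin{equation}\label{converse}
 d_N\ge\tfrac1{40}\qquad\text{for } N\ge4B\ln B .
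\end{equation}

Both spacing sequences are stationary, so (\ref{main}) passes to shorter strings.
Together with the rigidity bound (\ref{rigid}) below, it implies that every
correlation function of fixed order converges weakly to that of the GOE. There is
no implication in the other direction. Periodic repetition of the spacings of one
COE matrix of dimension $\lfloor\ln B\rfloor$ gives the right limit for all fixed
orders, but violates (\ref{main}) by the counting argument that proves
(\ref{converse}).

We first rewrite the spectral average. Take a symmetric unitary square root of
$\sigma_1$ on each bond. The matrix $S=\sigma_1^{1/2}\Sigma\sigma_1^{1/2}$ is
symmetric, unitary and conjugate to $\sigma_1\Sigma$. Put
$S(x)=e^{ixL/2}Se^{ixL/2}$ and, for $\phi\in\mathbb R^B$,
$D=\sum_be^{i\phi_b}P_b$. Let $x_\alpha(\phi)$, $\alpha\in\mathbb Z$, be the
ordered zeros of $\det(1-DS(x))$, labeled continuously in $\phi$, with $x_1(0)$
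the first positive level. They are the eigenvalues of the self--adjoint operator
\[
 H(\phi)=-i\frac{d}{dt}-\sum_b\phi_bV_b
 \quad\text{on}\quad\bigoplus_bL^2([0,L_b];\mathbb C^2),\qquad\psi(0)=S\psi(L),
\]
where $V_b$ is the indicator of bond $b$ divided by $L_b$. Following the
eigenphases of $DS(x)$ gives, away from the levels,
\begin{equation}\label{count}
 \#\{\alpha:x<x_\alpha\le\tilde x\}
 =\tilde x-x-\pi^{-1}\,\mathrm{Im}\big[\tr\ln(1-DS(\cdot))\big]_x^{\tilde x},
\end{equation}
and the last term is at most $2B$ in modulus. In the same way,
$x_\alpha(\phi+tL)=x_\alpha(\phi)-t$ and
$x_\alpha(\phi+2\pi e_b)=x_{\alpha-2}(\phi)$, where $L$ is read as a vector. The
labeled levels are therefore continuous functions on the torus $\mathbb T$
obtained from the hyperplane $\sum_b\phi_b=0$ by dividing out its points in
$2\pi\mathbb Z^B$. Raising all labels by two acts on the spacings as translation
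by $2L-2\pi e_1$, which is uniquely ergodic on $\mathbb T$ by (i). Hence the
spectral average exists. It is the mean, over the two parities of the first label,
of the law of $N$ spacings of $H(\phi)$ with $\phi$ uniform on $\mathbb T$. Both
parities are treated alike.

This already gives (\ref{converse}). The levels are $\Lambda B$--Lipschitz in the
maximum norm of $\phi$. So there are at most $2B^{3B}$ strings such that every
string of $N$ spacings is entrywise within $1/30$ of one of them. The density of
$(\tilde s_1,\dots,\tilde s_{N-1})$ is~\cite{Dyson}
\[
 \frac{N!\,\Gamma(3/2)^N}{N^N\,\Gamma(1+N/2)}\prod_{j<k}|e^{it_j}-e^{it_k}| ,
\]
with $t_j$ the eigenphases. The product is at most $N^{N/2}$, so the density is at
most $1$ for large $N$. An $\ell^1$ ball of radius $N/15$ in $\mathbb R^{N-1}$ has
volume at most $8e^{-N}$. Thus
$d_N\ge(\frac1{15}-\frac1{30})(1-16B^{3B}e^{-N})$, which proves (\ref{converse}).

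For (\ref{main}) it suffices to consider sequences of graphs with
$\Delta_g\ge B^{-o(1)}$: if no $\delta$ worked, a diagonal sequence of
counterexamples would be of this kind. We write $X\prec Y$, or $X=O_\prec(Y)$, if
for all $\gamma,p>0$ the probability of $|X|>B^\gamma Y$ is eventually below
$B^{-p}$. Polynomially many such bounds hold simultaneously. The norm $\|\cdot\|$
of a matrix or tensor is the Euclidean one; for maps between matrices it is the
induced operator norm. Rounding to integers is suppressed. We use the matrix
Freedman inequality~\cite{Tropp} in this form: a matrix martingale of polynomial
dimension that starts at zero, with increments bounded by $u$ and both predictable
quadratic variations bounded by $v^2$ in operator norm, has operator norm
$\prec u+v$. It also covers sums over a uniform subset of given size, by
conditioning an independent sample on its size.

\emph{We now open the graph.} Until further notice the $\phi_b$ are independent
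and uniform, and $S$ stands for $S(x)$. For a set $I$ of open bonds, let $D_c$ be
$D$ with its entries on $I$ set to zero, and let $\iota$ embed the amplitudes on
$I$ into $\mathbb C^{2B}$. For almost all $\phi$ we may define
$G=(1-D_cS)^{-1}$, the scattering states $\Psi=G\iota$, and the symmetric unitary
scattering matrix $S_I=\iota^\dagger S\Psi$. They satisfy
\begin{equation}\label{ward}
 \Psi\Psi^\dagger=G+G^\dagger-1,\qquad S\Psi=\bar\Psi S_I .
\end{equation}
The first identity follows from $\iota\iota^\dagger=1-D_cS(D_cS)^\dagger$. The
second says that the conjugate outgoing amplitudes solve the same equations as the
incoming ones.

Close the bonds in uniformly random order, and let the subscript $n$ indicate that
$n$ of them are still open. If $l$ is closed next, put $d=e^{i\phi_l}$ and
$\tau=d(1-d(S_n)_{ll})^{-1}$, a matrix supported on bond $l$. Writing
$\iota^\dagger$ for any restriction to fewer bonds,
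\begin{equation}\label{step}
 S_{n-1}=\iota^\dagger(S_n+S_n\tau S_n)\iota,\qquad\Psi_{n-1}=\Psi_nT^T,\qquad
 T=\iota^\dagger(1+S_n\tau),\qquad T^\dagger T=1+S_n\tau+(S_n\tau)^\dagger .
\end{equation}
As $\tau$ is a power series in $d$ without constant term, any product of factors
$\tau$ has mean zero.

We run this process simultaneously at a second energy $\tilde x$, marked by
tildes, with $\Delta=|x-\tilde x|\le2B^{1-\eps}$. Let $\cP$ erase all but the
diagonal $2\times2$ bond blocks of a matrix. On block--diagonal matrices define
the contraction and the projector
\[
 \cF_nX=\cP(S_nX\tilde S_n^\dagger),\qquad\Pi X=(\tr X/2n)\,1 ,
\]
and let $\zeta_n=\tr(S_n\tilde S_n^\dagger)/2n$. For $\Delta=0$ we have
$\cF_n\Pi=\Pi\cF_n=\Pi$. Because the graph is simple, $\cF_B$ is then unitarily
equivalent to the direct sum of $F$ and a map of norm at most $B^{-\kappa}$.
Nonzero $\Delta$ changes $\cF_B$ by $O(B^{-\eps})$.

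\emph{Our first claim is that the open graph stays flat and becomes perfectly
mixing: for each $\gamma>0$ there is $c>0$ such that}
\begin{align}
 w_{bb'}(n):=\|(S_n)_{bb'}\|^2&\prec\theta_n:=B^{-\kappa}+1/n
 &&(n\ge B^\gamma),\label{flat}\\
 \lambda_n:=\|\cF_n-\zeta_n\Pi\|&\prec B^{-c}
 &&(B^\gamma\le n\le B^{1-\gamma}).\label{mix}
\end{align}
Choose $0<\gamma_3\ll\gamma_2\ll\gamma_1\ll\min(\gamma,\kappa,\eps)$, and stop the
process when $w$ or $\tilde w$ first exceeds $\vartheta=B^{\gamma_1}\theta_n$.
Before that, for block--diagonal $X$ and arbitrary $Z$,
\begin{equation}\label{elem}
 \|P_lS_nX\|^2\le\vartheta\|X\|^2,\qquad
 \|\cP(S_nP_lZ)\|^2\le\vartheta\|P_lZ\|^2,\qquad
 \textstyle\sum_l\|P_lZ\|^2=\|Z\|^2 .
\end{equation}
In particular the block rows and columns of $\cF_n$ have norm
$O(\sqrt\vartheta)$. Inserting (\ref{step}) into $\cF_{n-1}$ produces two
increments. The part $\cN_l$ linear in $\tau$ or $\tilde\tau^\dagger$ has mean
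zero. By (\ref{elem}), each of $\cN_l$, $\sum_l\cN_l\cN_l^\dagger$ and
$\sum_l\cN_l^\dagger\cN_l$ has norm $O(\vartheta)$. The bilinear part is
$X\mapsto\cF_n(\tau(\cF_nX)\tilde\tau^\dagger)$. It obeys the same three bounds,
and its mean is $(\cF_n^2+O(\sqrt\vartheta))/n$. Freedman's inequality gives, for
$n<n_0$,
\begin{equation}\label{duhamel}
 \cF_n=\iota^\dagger\Big(\cF_{n_0}+\sum_{n<\nu\le n_0}\cF_\nu^2/\nu\Big)\iota
 +O_\prec(\sqrt\vartheta).
\end{equation}

This Riccati equation is solved by classical multiple scattering. Put $\rho=n/n_0$
and $\cH=\cF_{n_0}(1-(1-\rho)\cF_{n_0})^{-1}$. Then $\|\cH\|\le1/\rho$ and
$d\cH/d\rho=-\cH^2$, and the rows and columns of $\cH$ are
$O(\sqrt\vartheta/\rho)$. The open set is a uniform sample, so
$\|\cH(\iota\iota^\dagger-\rho)\cH\|\prec\sqrt\vartheta/\rho^2$. Therefore
$\iota^\dagger\cH\iota$ satisfies (\ref{duhamel}) with error
$O_\prec(\sqrt\vartheta/\rho^3)$. Since $\|\cF_\nu\|\le1$, Gronwall's inequality
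yields
\begin{equation}\label{ric}
 \|\cF_n-\iota^\dagger\cH\iota\|\prec\rho^{-6}\sqrt\vartheta ,
\end{equation}
as long as the right side is a negative power of $B$. Sampling also gives, for any
map $\cA$ known at stage $n_0$ whose block columns have norm at most $u$,
\begin{equation}\label{sample}
 \|\cA\iota\|\prec\sqrt\rho\,\|\cA\|+u ,
\end{equation}
and likewise for rows.

Apply this first with $n_0=B$ and $\rho=B^{-\gamma_2}$. For $\Delta=0$ the gap
implies $\|\cH-\Pi/\rho\|\prec1$, and nonzero $\Delta$ changes $\cH$ by
$O(B^{-\eps}/\rho^2)$. Hence $\lambda_n\prec B^{-\gamma_2/2}$ at
$n=B^{1-\gamma_2}$. Continue in finitely many stages with $\rho\ge B^{-\gamma_3}$.
Writing $\cF_{n_0}=\zeta\Pi+\cA$ and expanding in $\cA$,
\[
 \cH=c_1\Pi+\cA+c_2(\Pi\cA+\cA\Pi)+O(\lambda_{n_0}^2/\rho^3),\qquad|c_2|\le1/\rho .
\]
Since $\|\Pi\iota\|=\sqrt\rho$, (\ref{ric}) and (\ref{sample}) give
$\lambda_n\prec\lambda_{n_0}+\rho^{-6}\sqrt\vartheta$. Thus
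$\lambda_n\prec B^{-\gamma_2/2}$ until the process stops or $n$ reaches
$B^\gamma$.

It remains to show that the process does not stop. By (\ref{step}), $(S_n)_{bb'}$
is a martingale with increments at most $2(w_{bl}w_{lb'})^{1/2}$. We apply Azuma's
inequality in the phases and Freedman's in the choice of $l$, with a union bound
over dyadic values of the variance. This gives
\[
 w_{bb'}(n)\prec B^{-\kappa}+\vartheta^2
 +\sum_{\nu>n}\nu^{-1}\sum_lw_{bl}(\nu)\,w_{lb'}(\nu).
\]
Insert this bound once more for $w_{lb'}(\nu)$. We obtain sums
$\sum_{l,l'}u_lw_{ll'}(\nu')v_{l'}$, where $u,v\ge0$ have sum $2$ and squared norm
at most $2\vartheta$. Now $w_{ll'}=\langle P_l,\cF P_{l'}\rangle$, taken at
$\Delta=0$. Up to an error of norm $O_\prec(B^{-\gamma_2/2})$, we may replace
$\cF_{\nu'}$ by $\Pi$ if $\nu'\le B^{1-\gamma_2}$, and by $\iota^\dagger\cH\iota$
otherwise. The entries of $\Pi$ are $2/\nu'$. Those of $\cH$ are
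$O(B^{\gamma_2-\kappa})$, because $\cF_B$ is positive and unital. Hence
$w_{bb'}(n)\prec B^{\gamma_2}\theta_n+B^{-\gamma_2/2}\vartheta$, which is far below
$\vartheta$. As $\gamma_1$ is arbitrarily small, (\ref{flat}) and (\ref{mix})
follow.

Flatness also controls the closed bonds. For fixed $b,b'$, the set
$I'=I\cup\{b,b'\}$ is a uniform set conditioned on an event of probability at
least $B^{-2}$, so (\ref{flat}) applies to it. On $I'$ the matrix $SG$ equals
$S_{I'}(1-D_cS_{I'})^{-1}$. With $G=1+D_cSG$, (\ref{ward}) and the time--delay
matrix $Q_n=\Psi_n^\dagger L\Psi_n$, we find
\begin{equation}\label{green}
 \|(SG)_{bb'}\|^2+\|(\Psi_n\Psi_n^\dagger-1)_{bb'}\|^2\prec\theta_n,\qquad
 \tr Q_n=2\pi+O_\prec(\sqrt{\theta_n}).
\end{equation}
In particular $G$ has operator norm $\prec B\sqrt{\theta_n}$. By a Neumann series,
$\Psi_n(z)$ is analytic for $|z-x|\le\theta_n^{-1/3}$, and there it equals
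$\Psi_n(x)$ multiplied from the left by $1+O_\prec(\theta_n^{1/6})$. Bounds on
$Q_n$ thus extend from integer $x$ to all real $|x|\le B^3$, the only range we
shall need.

The normalized eigenfunctions have amplitudes
$a_\alpha=e^{-ix_\alpha L/2}\psi_\alpha(L)$, with
$a_\alpha=DS(x_\alpha)a_\alpha$ and $a_\alpha^\dagger La_\alpha=1$. By the symmetry
of $S$ we may choose $\bar a_\alpha=S(x_\alpha)a_\alpha$. Then the numbers
$a_\alpha^\dagger P_ba_\beta$ are real, and
$(V_b)_{\alpha\beta}=a_\alpha^\dagger P_ba_\beta\,
\mathrm{sinc}[(x_\alpha-x_\beta)L_b/2]$. For $\eta=\mathrm{Im}\,z\ge B^\gamma$ and
$|z-x_\alpha|\le B^\kappa$ we have the local law
\begin{equation}\label{local}
 \sum_\beta\frac{(V_b)_{\alpha\beta}^2}{x_\beta-z}
 =\|P_ba_\alpha\|^2\Big(\frac i2+O_\prec(\eta^{-1/2})\Big).
\end{equation}
Indeed, integrating $(H-z)\psi=V_b\psi_\alpha$ along the bonds expresses the left
side as the expectation of $i[(1-SDe^{izL})^{-1}-\frac12]$ in the vector
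$P_b\psi_\alpha(0)$, up to factors $1+O(B^{\kappa-1})$. It therefore suffices to
show $\|S_{\{b\}}(z)\|\prec\eta^{-1/2}$. The matrix $S_{\{b\}}$ is a bounded
holomorphic function of the other phase factors, which are now damped by
$e^{-\eta L_{b'}}$, so it equals its Poisson integral. Each Poisson kernel contains
the uniform measure with a weight of order $\eta/B$, and integrating a phase
uniformly opens its bond. Thus $S_{\{b\}}(z)$ is an average of blocks $(S_I)_{bb}$
at real energy, with $|I|$ of order $\eta$. Jensen's inequality and (\ref{flat})
bound all its moments, and Cauchy's estimate gives uniformity in $z$. This proves
(\ref{local}). Keeping only $\beta=\alpha$ in the imaginary part shows that
$\|P_ba_\alpha\|\prec1$.

\emph{We turn to the central estimate.} A multilinear form in the amplitudes pulls
back through $\Psi_n$ to a tensor $K$ on the open bonds. Let it have a fixed number
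of slots $j$, each with energy $x$ or $\tilde x$ and corresponding matrices
$S_j,T_j,\tau_j$. One step maps $K$ to $(\bigotimes_jT_j)K$. We show that $K$ can
grow only through its traces, which play the part of the zero modes of the
$\sigma$--model.

For two slots of equal energy let $\tr_{jj'}K$ be the contraction with $\bar S_j$,
and put $\Theta=\sum\|\tr_{jj'}K\|^2/2n$, summed over such pairs. For a set $\mu$
of disjoint ordered pairs $(j,j')$, let $Z_\mu$ arise from $K$ by applying
$S_{j'}^\dagger$ in the second slot of each pair, and then $\cP$ in each pair. Let
$\cD$ denote $n$ times the conditional mean change in one step. Then
\begin{align}
 \cD\|Z_\mu\|^2&\le-1_{\mu\ne\emptyset}\|Z_\mu\|^2
 +2\,\mathrm{Re}\sum_{(j,j')\in\mu}\langle Z_\mu,\cF_{jj'}Z_\mu\rangle
 +C\sum_{\mu'}\|Z_{\mu'}\|^2+C\sqrt\vartheta\,\|K\|^2,\label{drift}\\
 \cD\Theta&\le C\Theta+C\|K\|^2/n .\label{drift2}
\end{align}
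Here $\mu'$ runs over the extensions of $\mu$ by one pair, $\cF_{jj'}$ is $\cF_n$
for the energies of $j$ and $j'$, and $C$ depends only on the number of slots.

To verify (\ref{drift}), note that by (\ref{ward}) a pair of slots, read as a
matrix $Z$ before $\cP$ is applied, evolves into $T_jZT_{j'}^\dagger$. Thus $\cP Z$
becomes the restriction of $\cP Z+\cB_lZ$, where
\[
 \cB_lZ=\cP\big(S_j\tau_jZ+Z\tau_{j'}^\dagger S_{j'}^\dagger
 +S_j\tau_jZ\tau_{j'}^\dagger S_{j'}^\dagger\big).
\]
By (\ref{elem}), $\sum_l\cB_l^\dagger\cB_l\le C\vartheta$ and
$\sum_l\cB_l\cB_l^\dagger\le C$, while
$\sum_l\E\cB_l=\cF_{jj'}\cP+O(\sqrt\vartheta)$. The new value of $\|Z_\mu\|^2$ is
$\langle Z_\mu+Z',\Omega_l(Z_\mu+Z')\rangle$. Here $Z'$ collects the terms with at
least one factor $\cB_l$, and $\Omega_l$ acts as $1-P_l$ in each paired slot and as
$T_j^\dagger T_j$ in each free slot. We have
\[
 \textstyle\sum_l\|Z'\|^2\le C\vartheta\|K\|^2,\qquad
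 \sum_l\|(\Omega_l-1)Z_\mu\|^2\le C\|K\|^2 .
\]
So the terms containing $Z'$ sum to $2\,\mathrm{Re}\sum_l\langle Z_\mu,Z'\rangle$
up to $O(\sqrt\vartheta)\|K\|^2$. Terms of $Z'$ with several factors $\cB_l$
contribute an error of the same size, as one sees by moving one factor to the left
of the scalar product. Those with a single factor give the second term of
(\ref{drift}).

In $\langle Z_\mu,\Omega_lZ_\mu\rangle$ we expand $T_j^\dagger T_j$ by
(\ref{step}). The term without $\tau$ gives the first term of (\ref{drift}), since
every entry of $Z_\mu$, $\mu\ne\emptyset$, is deleted for at least one $l$. Any
other term with nonzero mean contains $S_j\tau_j$ in one free slot and
$(S_{j'}\tau_{j'})^\dagger$ in another. By the Cauchy--Schwarz inequality its sum
over $l$ is at most $C\|Z_{\mu\cup(j,j')}\|\,\|Z_{\mu\cup(j',j)}\|$. This proves
(\ref{drift}). For (\ref{drift2}), observe that
$\tr(TZT^\dagger)-\tr Z=\tr[(S_n\tau+\tau^\dagger S_n^\dagger)Z]$ has mean zero,
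and that its squared norms sum over $l$ to at most $C\|K\|^2$. The free slots are
treated as before.

From now on the process is stopped whenever an established bound fails by an
arbitrarily small power of $B$. The choice $\mu=\emptyset$ always gives
$\cD\|K\|^2\le C\|K\|^2$. Suppose in addition that $\cF_{jj'}$ is within $B^{-c}$
of $\Pi$ for equal energies, and of zero for unequal ones. For a large constant
$C_0$ put $\cV=\sum_\mu C_0^{|\mu|}\|Z_\mu\|^2$, which is comparable to $\|K\|^2$.
In $\cD\cV$ the first term of (\ref{drift}) absorbs the third. After decreasing
$c$, we obtain
\begin{equation}\label{lyap}
 \cD\cV\le C\,\Xi,\qquad\cD\Xi\le C\,\Xi,\qquad\Xi:=\Theta+B^{-c}\cV .
\end{equation}

As a first application take $K=(S_nQ_n)^{\otimes p}$, the pull--back of
$(SL)^{\otimes p}$ at a single energy. A contraction between two different factors
is a matrix product and does not increase the norm. Together with (\ref{green}) and
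Young's inequality, this gives
\[
 \Theta\le C\big(\|Q_n\|^{2p-2}+\|Q_n\|^{2p}\big)/n
 \le C\cV/\ln B+C(n^{-1}\ln B)^p .
\]
Initially $\|Q_B\|^2=O(1/B)$. We use $\cD\|K\|^2\le C\|K\|^2$ down to
$n=B^{1-\gamma}$ and (\ref{lyap}) from there on. Since $\sum_n1/n=O(\ln B)$, we get
$\E\|Q_n\|^{2p}\le CB^{C\gamma}(n^{-1}\ln B)^p$. For each $p$ we may take $\gamma$
arbitrarily small, so
\begin{equation}\label{Q}
 \|Q_n\|^2\prec1/n .
\end{equation}
Differentiating $S_n$ gives $\partial_xS_n=i\hat Q_n$, where the symmetric matrix
$\hat Q_n=\frac12\Psi_n^T(SL+LS)\Psi_n$ obeys $\|\hat Q_n\|\le\|Q_n\|$ and
$\tr(S_n^\dagger\hat Q_n)=\tr Q_n$. Integrating in $x$, we find
\begin{equation}\label{diff}
 \|S_n-\tilde S_n\|\prec\Delta/\sqrt n,\qquad
 |1-\zeta_n|=\frac{\pi\Delta}{n}\big(1+o(1)+O_\prec(\Delta/n)\big).
\end{equation}

Two consequences follow. First, $\tr\ln(1-DS)$ is the sum of
$\tr\ln(1-d(S_n)_{ll})$ over the steps with $n>B^\gamma$, plus a remainder whose
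imaginary part is $O(B^\gamma)$. The difference of these sums at $x$ and $\tilde x$
is a martingale. For $\Delta\le B^{\kappa/2}$ its variance is
$\prec\sum_nn^{-1}\min(\Delta^2/n,n\theta_n)\prec1$. By (\ref{count}) the spectrum
is therefore rigid:
\begin{equation}\label{rigid}
 x_\beta-x_\alpha-(\beta-\alpha)\prec1
 \qquad(|\beta-\alpha|\le\tfrac12B^{\kappa/2}).
\end{equation}
Second, distant energies decouple. For $\rho\ge B^{-2\gamma'}$ with $\gamma'>0$
small, (\ref{mix}) and (\ref{ric}) give
\[
 \|\cF_n\|\le\frac{\rho\,|\zeta_{n_0}|}{|1-(1-\rho)\zeta_{n_0}|}
 +O_\prec(B^{-2\gamma'}).
\]
At $n_0=\Delta B^{\gamma'}$ we have $|1-\zeta_{n_0}|\ge B^{-\gamma'}$ by
(\ref{diff}). One stage with $\rho=B^{-2\gamma'}$ makes the right side
$O_\prec(B^{-\gamma'})$, and the later stages keep it so. Hence, for all small
$\gamma'>0$,
\begin{equation}\label{decouple}
 \|\cF_n\|\prec B^{-\gamma'}\qquad(B^\gamma\le n\le\Delta B^{-\gamma'}).
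\end{equation}

We can now treat the tensor that governs the motion of the levels,
\[
 K_n(x,\tilde x)=\sum_bL_b\,X_b(x)\otimes X_b(\tilde x),\qquad
 X_b=\Psi_n^TSP_b\Psi_n .
\]
Call a tensor \emph{reducible} if it is a sum of products $\hat Q\otimes Y$, with
$\hat Q$ on two slots of equal energy and $Y$ arbitrary. The evolution preserves
this property. \emph{Our second claim is that, for $B^\gamma\le m\le B^\kappa$, the
tensor $K_m$ is reducible up to a remainder $K^\circ$ with}
\begin{equation}\label{wick}
 \|K^\circ\|^2\prec
 \begin{cases}
  B^{-2\kappa},&\Delta=0,\\
  B^{-1}+B^{-\kappa}\Delta^{-1}+\Delta^{-2},&\Delta\ge m^2 .
 \end{cases}
\end{equation}
Since $\langle X_b,X_{b'}\rangle=\|(\Psi_n\Psi_n^\dagger)_{bb'}\|^2$, the bounds
(\ref{green}) and (\ref{Q}) give
$\|K_n\|^2\prec1/B+\theta_n\|Q_n\|^2\prec1/B+\theta_n/n$. We start at $n=B^\kappa$
in the first case and at $n=\Delta B^{-\gamma'}$ in the second, so that
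(\ref{lyap}) applies. As $\gamma'$ is arbitrarily small, it suffices to show that
the remainder does not grow.

For slots of equal energy let
$\mathcal T_{jj'}K=\hat Q_n\otimes\tr_{jj'}K/\tr Q_n$. By (\ref{Q}), this map has
norm $\prec1$. Moreover $\tr_{jj'}(1-\mathcal T_{jj'})=0$, and $\tr_{jj'}$ commutes
with $\mathcal T$ for a disjoint pair. For an overlapping pair,
$\|\tr_{jj'}\mathcal TK\|\le\|\mathcal TK\|$. Hence
$K'=\prod(1-\mathcal T_{jj'})K$, with the product over unordered pairs in any
order, differs from $K$ by a reducible tensor, and $K'$ and all its traces have
norm $\prec\|K\|$. For $(K')^{\otimes p}$ this means $\Xi\prec B^{-c}\|K\|^{2p}$.
Let it evolve through a stage with $\rho^{-C}\le B^{c}$. By (\ref{lyap}), the
conditional $2p$--th moment of the norm of the evolved $K'$ is at most
$B^{\gamma''}\|K\|^{2p}$, for any $\gamma''>0$. We subtract again and repeat. The
number of stages depends on $p$ and $c$, but not on $\gamma''$. Multiplying the
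moment bounds and applying Markov's inequality at the end proves (\ref{wick}).

What does (\ref{wick}) say about the levels? Change $\phi$ by $\sqrt h\,\xi$, with
independent centered Gaussians $\xi_b$ of variance $L_b$. In perturbation theory
$x_\alpha$ moves by $\sqrt h\,\dot x_\alpha$, plus a second--order term of mean
$hf_\alpha$, where
\[
 M_{\alpha\beta}:=\E\dot x_\alpha\dot x_\beta
 =\sum_bL_b(V_b)_{\alpha\alpha}(V_b)_{\beta\beta},\qquad
 f_\alpha=\sum_{\beta\ne\alpha}\frac{R_{\alpha\beta}}{x_\alpha-x_\beta},\qquad
 R_{\alpha\beta}=\sum_bL_b(V_b)_{\alpha\beta}^2 .
\]
Dyson's motion has $R_{\alpha\beta}=r$ and
$M_{\alpha\beta}=2r\delta_{\alpha\beta}$. We shall recover these values with
$r=1/2\pi$. Fix the scales
\[
 \ell=B^{\min(\kappa,\eps)/1000},\qquad m=\ell^6,\qquad\ell_1=m^5,\qquad
 m_1=\ell_1^8 .
\]

Consider first a window of $\ell_1$ consecutive levels, an integer $x$ near its
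center, and the stage with $m_1$ open bonds. We have
$a_\alpha-\Psi(x)\iota^\dagger a_\alpha=GD_c[S(x_\alpha)-S(x)]a_\alpha$. By
(\ref{green}), $\Psi(x)\iota^\dagger a_\alpha$ and its image under $S(x)$ agree on
every bond with $a_\alpha$ and $\bar a_\alpha$ up to
$O_\prec(\ell_1/\sqrt{m_1})$. So the vectors $\iota^\dagger a_\alpha$ are
orthonormal for the bilinear form $\hat Q$, to the same accuracy. We make them
exactly orthonormal with the inverse square root of their Gram matrix. This changes
the amplitudes on each bond by $O_\prec(\ell_1^{-2})$. The vectors have squared
norm $\prec m_1$, so inserting them into (\ref{wick}) gives
\begin{multline*}
 \sum_bL_b(V_b)_{\alpha\beta}(V_b)_{\alpha'\beta'}
 =\delta_{\alpha\beta}Y_{\alpha'\beta'}+\delta_{\alpha'\beta'}Y_{\alpha\beta}\\
 +\delta_{\alpha\alpha'}Y'_{\beta\beta'}+\delta_{\beta\beta'}Y'_{\alpha\alpha'}
 +\delta_{\alpha\beta'}Y'_{\beta\alpha'}+\delta_{\beta\alpha'}Y'_{\alpha\beta'}
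 +O_\prec(\ell_1^{-2}).
\end{multline*}
We have taken real parts and averaged over the symmetries of the left side, so that
only two real symmetric matrices $Y,Y'$ occur.

In particular
$R_{\alpha\beta}=Y'_{\alpha\alpha}+Y'_{\beta\beta}+O_\prec(\ell_1^{-2})$ for
$\alpha\ne\beta$. Since $R_{\alpha\beta}\prec1$, also $Y'_{\alpha\alpha}\prec1$.
Sum the imaginary part of (\ref{local}) with weights $L_b$ at
$z=x+i\sqrt{\ell_1}$. Levels outside the window contribute $O(\ell_1^{-1/2})$, by
(\ref{local}) at $z=x+i\ell_1$. With (\ref{rigid}) we get
$\pi(Y'_{\alpha\alpha}+\overline{Y'})=\frac12+O_\prec(\ell_1^{-1/4})$, where
$\overline{Y'}$ is the Lorentzian mean of the $Y'_{\beta\beta}$. Taking this mean
over $\alpha$ determines $\overline{Y'}$, and hence each $Y'_{\alpha\alpha}$.
Within the window, therefore,
\begin{equation}\label{near}
 R_{\alpha\beta}=r+O_\prec(\ell_1^{-1/4})\quad(\alpha\ne\beta),\qquad
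 M_{\alpha\beta}=Y_{\alpha\alpha}+Y_{\beta\beta}
 +\big(2r+O_\prec(\ell_1^{-1/4})\big)\delta_{\alpha\beta}+O_\prec(\ell_1^{-2}).
\end{equation}

For distant levels we use the stage with $m$ open bonds. Divide the labels
$1,\dots,N$ into groups of $\ell$ consecutive ones. In the interval occupied by a
group choose a large fixed number of integer nodes $z_k$, evenly spaced, with
Lagrange polynomials $q_k$. The function $X_b(z)$ is analytic and $O(B)$ on a disc
of radius of order $\ell^2$. With enough nodes we thus have, for $\alpha$ in the
group,
\[
 (V_b)_{\alpha\alpha}=\sum_kq_k(x_\alpha)\,
 (\iota^\dagger a_\alpha)^TX_b(z_k)\,\iota^\dagger a_\alpha+O_\prec(B^{-2}).
\]
Let $\mathsf P$ be the real orthogonal projector that removes, in each group, the
constants and the real and imaginary parts of the functions
$\alpha\mapsto q_k(x_\alpha)(\iota^\dagger a_\alpha)^T\hat Q(z_k)\iota^\dagger a_\alpha$.
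It removes $O(1)$ dimensions per group.

For two groups more than $\ell_1/2$ labels apart, $M_{\alpha\beta}$ is a combination
of the tensors $K_m$ at pairs of nodes. Their reducible parts drop out of
$\mathsf PM\mathsf P$. The square of what remains of $M_{\alpha\beta}$ is
$\prec m^4(B^{-1}+B^{-\kappa}\Delta^{-1}+\Delta^{-2})$, where $\Delta$ is
comparable to $|\alpha-\beta|$ by (\ref{rigid}). The sum over $\beta$ is
$\prec m^4(N/B+B^{-\kappa}+1/\ell_1)\prec1/m$. This is where the number of levels
has to stay below the number of bonds. For closer groups we use (\ref{near}).
Altogether,
\begin{equation}\label{far}
 \|\mathsf PM\mathsf P-2r\mathsf P\|^2\prec N/m .
\end{equation}
The statements (\ref{local}), (\ref{rigid}), (\ref{near}) and (\ref{far}) are
unchanged by a translation of the spectrum. If $\phi$ is uniform on $\mathbb T$ and
$t$ on $[0,2)$, the phases $\phi+tL$ are independent and uniform. So the four
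statements also hold for $\phi$ uniform on $\mathbb T$, to which we now return.

\emph{The last step is to construct the matching.} Let $W$ be uniformly distributed
among the symmetric unitary $N\times N$ matrices of determinant one. Lift its
eigenphases to an increasing sequence whose terms $1,\dots,N$ sum to zero, multiply
by $N/2\pi$ and add $(N+1)/2$. The resulting levels $y_\alpha$ are continuous in
$W$, satisfy $y_{\alpha+N}=y_\alpha+N$, and have the spacings $\tilde s_\alpha$.
For a COE matrix $U$, the moment formula of~\cite{KSn} bounds
$\E\exp[\pm\mathrm{Im}\tr\ln(1-U)]$ by a fixed power of $N$. Markov's inequality on
a grid of angles then gives $y_\alpha-\alpha\prec1$.

Let $\chi$ be smooth, with $0\le\chi'\le1$, $\chi'=1$ on $[-1,1]$ and $\chi'=0$
outside $[-2,2]$. Put $\chi_k(t)=\ell\chi(t/\ell-k)$ and define the cost
\[
 \mathcal C(\phi,W)=\sum_{3\le k\le N/\ell-3}\ \min_{c_k\in\mathbb R}\
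 \sum_\alpha\big[\chi_k(x_\alpha+c_k)-\chi_k(y_\alpha)\big]^2 .
\]
This function is continuous and semiconcave, also at level crossings. To see this,
represent the finitely many relevant levels locally as eigenvalues of two smooth
Hermitian matrices, padded with constants to the same range of labels. By the
Hoffman--Wielandt inequality, the inner sum is the minimum over unitary
conjugations of a squared Euclidean distance between smooth matrices. So
$\mathcal C$ is locally a minimum of uniformly $C^2$ functions.

Choose a coupling of $\phi$ and $W$ that minimizes $\E\,\mathcal C$; one exists by
compactness. We perturb it without changing its marginals. Replace $\phi$ by
$\phi+\sqrt h(\xi-L\sum_b\xi_b/\pi)$, where the multiple of $L$ only translates the
spectrum. Write $W=Oe^{it}O^T$ with $O$ orthogonal and $t$ diagonal, and replace it
by $Oe^{it/2}e^{2\pi i\sqrt hA/N}e^{it/2}O^T$. Here $A$ is a traceless GOE matrix
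whose off--diagonal entries have variance $r$. This gives
$\dot y_\alpha=A_{\alpha\alpha}$ and the force
$\tilde f_\alpha=r\sum_{\beta\ne\alpha}(y_\alpha-y_\beta)^{-1}$, summed
symmetrically. Given $(\phi,W)$, we are free to couple $A$ to $\xi$. For $M'\ge0$
one has $\|M'^{1/2}-\sqrt{2r}\|\le\|M'-2r\|/\sqrt{2r}$. So (\ref{far}) allows a
jointly Gaussian choice with
\begin{equation}\label{noise}
 \E_{\xi,A}\|\mathsf P(\dot x-\dot y)\|^2\prec N/m .
\end{equation}

Let $\mathcal G(\phi,W)$ be the upper limit, as $h\to0$, of the mean change of
$\mathcal C$ divided by $h$. Semiconcavity bounds these quotients from above, so
minimality and Fatou's lemma give
\begin{equation}\label{opt}
 \E\,\mathcal G\ge0 .
\end{equation}
Almost surely the multiplicities are locally constant, and perturbation theory
applies. Degenerate pairs then have $R_{\alpha\beta}=0$ and are omitted from
$f_\alpha$. They cannot occur where (\ref{near}) holds.

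Consider one term $k$ of the cost. Drop the index of $\chi_k$, absorb the
minimizing $c_k$ into $x_\alpha$, and put
$u_\alpha=\chi(x_\alpha)-\chi(y_\alpha)$. By the rigidity of both spectra the
minimum is $\prec\ell$. This forces $x_\alpha-y_\alpha\prec1$ for
$|\alpha-k\ell|\le5\ell$, so only the six groups around $k\ell$ contribute. To
bound $\mathcal G$ from above we let $c_k$ move so as to subtract from $\dot x$ its
mean over these groups. Call the result $\dot x^\circ$. By (\ref{near}), its
covariance matrix is at most $3r$. The contribution to $\mathcal G$ is at most
\begin{multline}\label{gen}
 \sum_\alpha\E\big[\chi'(x_\alpha)\dot x^\circ_\alpha
 -\chi'(y_\alpha)\dot y_\alpha\big]^2
 +\sum_\alpha u_\alpha\,\E\big[\chi''(x_\alpha)(\dot x^\circ_\alpha)^2
 -\chi''(y_\alpha)\dot y_\alpha^2\big]\\
 +2\sum_\alpha u_\alpha\big[\chi'(x_\alpha)f_\alpha
 -\chi'(y_\alpha)\tilde f_\alpha\big].
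\end{multline}
Since $\chi''=O(1/\ell)$, the second sum is $\prec1$. The projector $\mathsf P$
annihilates constants and removes $O(1)$ dimensions per group. So the first sum is
at most $O_\prec(1)$ plus a constant times the part of (\ref{noise}) that belongs
to the six groups.

In the third sum put $\eta=\sqrt\ell$ and $\omega(t)=\eta^2/(t^2+\eta^2)$, and
split $1/t=\omega(t)/t+t/(t^2+\eta^2)$. The second part contributes
$O_\prec(\eta^{-1/2})$ to $f_\alpha$, by the real part of (\ref{local}). The terms
of the first part with $|\alpha-\beta|>\ell$ contribute $O(1/\eta)$, by the
imaginary part. Rigidity gives the same bounds for $\tilde f_\alpha$.

The remaining terms combine in pairs $\alpha<\beta$. Put $X=x_\beta-x_\alpha$,
$Y=y_\beta-y_\alpha$, $p=R_{\alpha\beta}\,\omega(X)$ and $\tilde p=r\,\omega(Y)$.
Integration along the segment from $(x_\alpha,y_\alpha)$ to $(x_\beta,y_\beta)$
gives
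\[
 u_\beta\chi'(x_\beta)-u_\alpha\chi'(x_\alpha)=c'X-cY,\qquad
 u_\beta\chi'(y_\beta)-u_\alpha\chi'(y_\alpha)=cX-c''Y .
\]
Here $c\ge0$ is the mean of $\chi'(x)\chi'(y)$ on the segment, and $c',c''$ equal
$c+O_\prec(1/\ell)$. The pair contributes twice
\begin{equation}\label{pair}
 -\,c\,\frac{(\sqrt p\,Y-\sqrt{\tilde p}\,X)^2}{XY}
 +c\,(\sqrt p-\sqrt{\tilde p})^2+p\,(c'-c)+\tilde p\,(c''-c).
\end{equation}
The only singular term is nonpositive, so no estimate on small spacings is needed.
By (\ref{near}) and $X-Y\prec1$, the other three terms are $\prec\omega(Y)/\ell$,
and their sum over $\beta$ is $\prec1/\eta$. We keep the singular term only for
$\beta=\alpha+1$ and $|\alpha-k\ell|\le\ell/2$. There $c=1$, $XY\prec1$, and
$p,\tilde p=r+O_\prec(1/\ell)$. Summing over $k$, we find for every $\gamma>0$
\[
 \mathcal G\le B^\gamma N\eta^{-1/2}
 -B^{-\gamma}\sum_{4\ell\le\alpha\le N-4\ell}(s_\alpha-\tilde s_\alpha)^2 ,
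\]
outside an event whose probability is smaller than any power of $1/B$.

On that event take $A$ independent of $\xi$, and use (\ref{gen}) and (\ref{pair})
for all pairs. By (\ref{count}) and
$\sum_\beta R_{\alpha\beta}=\|a_\alpha\|^2=O(B)$, the spacings and all nonsingular
terms are bounded by a fixed power of $B$. The event is therefore negligible. Now
(\ref{opt}) shows that the mean of $(s_\alpha-\tilde s_\alpha)^2$ over these labels
is at most $2B^{2\gamma}\eta^{-1/2}$. The $O(\ell)$ labels at the ends are
negligible by rigidity. By the Cauchy--Schwarz inequality,
$d_N\le B^{2\gamma}\ell^{-1/8}$ for large $B$, which proves (\ref{main}).

In conclusion, the spectrum of an individual chaotic graph reproduces the joint
spacing distribution of a random matrix over $B^{1-\eps}$ consecutive levels, and
cannot do so over $4B\ln B$ levels. This gives a rigorous counterpart, with the
optimal exponent, to the remark of Gnutzmann and Altland on correlations of high
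order. We assumed (i) incommensurate and (ii) comparable lengths, (iii)
polynomially small transition probabilities, and (iv) a gap that closes at most as
a small power of $B$. The last two conditions are more restrictive than those of
the saddle--point argument in~\cite{GA}. In particular, our proof does not cover
Neumann vertices, whose reflection probability is close to one, or gap exponents up
to $1/2$. The behavior between $B^{1-\eps}$ and $B\ln B$ levels also remains open.

\end{document}
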